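\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Unstable self-similar solutions and non-uniqueness\\ for the surface diffusion flow equation with Lipschitz initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The surface diffusion flow equation is known to be well posed, with stable self-similar solutions, for Lipschitz graphs of nearly constant slope.
We prove that both uniqueness and stability fail for large slopes, already for surfaces in $\R^3$.
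Every sufficiently sharp circular cone has an embedded axisymmetric self-similar evolution, and each of its axisymmetric self-similar evolutions is linearly unstable.
This establishes the instability of sharp tips suggested by the computations of Nichols and Mullins in 1965.
We deduce that the cone, and any closed surface with such a tip, has uncountably many smooth embedded evolutions.
Mullins' thermal grooving problem has the same non-uniqueness for suitable Lipschitz initial graphs, for every contact angle and in every dimension $N\ge2$.
\end{abstract}

\section{Introduction}\label{SI}

We study the surface diffusion flow equation
\begin{equation}\label{E1}
V=-\Delta_\Gamma H\quad\text{on }\Gamma(t)
\end{equation}
for hypersurfaces $\Gamma(t)$ in $\R^{N+1}$.
Here $V$ is the normal velocity and $H$ is the sum of the principal curvatures, both with respect to a unit normal $\n$.
In Mullins' model of thermal grooving \cite{Mu}, $\Gamma(t)$ lies in the half space $\{x_N\ge0\}$ and satisfies the contact angle and no-flux conditions
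\begin{equation}\label{E2}
\nu\cdot\n=\sin\theta,\qquad \nu\cdot\nabla_\Gamma H=0\quad\text{on }\Gamma(t)\cap\{x_N=0\},
\end{equation}
where $\nu=-e_N$ and $|\theta|<\pi/2$.

These equations are invariant under the scaling $(X,t)\mapsto(\sigma X,\sigma^4t)$, so Lipschitz graphs form a critical class of initial data.
H.~Koch and T.~Lamm \cite{KL} solved \eqref{E1} for entire graphs of small slope and obtained a self-similar solution from each nearly flat cone.
H.~Du and N.~K.~Yip \cite{DY} proved that these solutions are stable.
For \eqref{E1}, \eqref{E2}, after the one-dimensional works \cite{AG,AK}, Y.~Giga and S.~Katayama \cite{GK26} proved existence, uniqueness and stability for all $N$ and $\theta$.
They assume that the initial gradient is uniformly close to $(\tan\theta)e_N$.

One would like to know whether such a theory holds without smallness.
It does for the mean curvature flow, where an entire Lipschitz graph of any slope has a smooth evolution \cite{EH}, unique by the comparison principle.
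We show that it does not for surface diffusion.
Let
\[
C_\alpha=\{(x,z)\in\R^2\times\R\mid z=|x|\cot\alpha\}
\]
be the circular cone of half angle $\alpha$.
For every sufficiently small $\alpha$ we prove the following.
\begin{enumerate}
\item[(i)] (Instability) There is a smooth embedded axisymmetric self-similar solution starting from $C_\alpha$.
Every axisymmetric self-similar solution starting from $C_\alpha$ is linearly unstable, with growth rate at least of order $\alpha^{-2}$ in logarithmic time.
\item[(ii)] (Non-uniqueness) Uncountably many smooth embedded solutions of \eqref{E1} start from $C_\alpha$.
The same holds for every closed surface which is smooth except for one tip of this shape, in particular for convex ones.
All these solutions satisfy the scale-invariant curvature estimates, and in the closed case the energy equality.
\item[(iii)] (Mullins' problem) For every $N\ge2$ and every $\theta$, there is a Lipschitz graph from which uncountably many smooth embedded solutions of \eqref{E1}, \eqref{E2} start.
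\end{enumerate}

The evolution of $C_\alpha$ is the classical model for the blunting of a heated field-emission tip.
F.~A.~Nichols and W.~W.~Mullins \cite{NM} found numerically that the tip approaches a self-similar shape only when $\alpha$ exceeds about $3^\circ$.
C.~Lamstaes and J.~Eggers \cite{LE} computed self-similar profiles for smaller angles as well.
These oscillate strongly near the tip, and they proposed this as the reason for the observed fragility of sharp tips.
Statement (i) shows that the profiles exist for all small angles and are unstable.
To our knowledge this had not been proved, and no example of non-uniqueness for \eqref{E1} from a Lipschitz graph or a convex surface was known.
Related rigorous results are the instability of thin periodic cylinders \cite{LS} and G.~Wheeler's construction of self-similar pinch-off \cite{Wh}.

The idea that an unstable self-similar solution causes non-uniqueness is due to H.~Jia and V.~\v{S}ver\'ak \cite{JS}.
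See \cite{ABC,HWY} for the Navier--Stokes equations, \cite{LP} for the Keller--Segel system and \cite{DOS} for the Ricci flow.
Non-uniqueness for the mean curvature flow from a double cone \cite{ACI} comes from a choice of topology.
In contrast, all our solutions are homeomorphic to the initial surface.

The main difficulty is to prove instability, since the profile is not explicit and the linearized operator is not self-adjoint.
We proceed in three steps.
First, starting from an identity of \cite{RW,GK25}, we find a monotone quantity along the profile curve.
It bounds $\int|\nabla H|^2$ by a constant independent of $\alpha$, and it forces the maximal curvature $K$ to be at least of order $\alpha^{-1/2}$.
It also allows us to construct the profiles by shooting.
Second, at the length scale $1/K$ the linearized operator is close to one which has a self-adjoint structure and a Rayleigh--Plateau instability.
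No spectral gap is available, so we transfer the instability by a complex-analytic argument modeled on that of S.-H.~Tang and M.~Zworski \cite{TZ} for resonances.
Third, we pass to the nonlinear equation through approximate solutions of infinite order, in the spirit of E.~Grenier \cite{Gr}.

The results are stated in Section~\ref{SB}.
Section~\ref{SE} contains the estimates of profile curves, and Section~\ref{SC} their construction.
Linear instability is proved in Section~\ref{SL} and non-uniqueness in Section~\ref{SP}.
Appendix~\ref{SA} collects the direct computations.

\section{Notation and main results}\label{SB}

On a surface in $\R^3$ we write $X$ for the position vector, $X^\top$ for its tangential part and $A$ for the second fundamental form.
The operators $\nabla$, $\dv$, $\Delta$ are intrinsic.
Put $e^{4\tau}=4t$ and $\Gamma(t)=e^\tau\Sigma_\tau$.
Then \eqref{E1} becomes
\begin{equation}\label{ERes}
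V=-\Delta H-X\cdot\n\quad\text{on }\Sigma_\tau,
\end{equation}
and self-similar solutions correspond to surfaces $\Sigma$ with
\begin{equation}\label{EExp}
\Delta H+X\cdot\n=0 .
\end{equation}
By an \emph{expander of half angle} $\alpha\in(0,\pi/2)$ we mean a smooth immersed surface of revolution about the $z$-axis, diffeomorphic to $\R^2$, which satisfies \eqref{EExp} and whose end is a graph $z=U(|x|)$ with
\begin{equation}\label{EEnd}
\partial_r^k\bigl(U(r)-r\cot\alpha\bigr)=o(r^{1-k})\quad\text{as }r\to\infty,\quad k=0,1,2,\dots
\end{equation}
In particular $|\nabla^kA|=O(|X|^{-1-k})$.
The linearization of \eqref{ERes} at $\Sigma$ is $\partial_\tau\phi=\cL\phi$, where
\begin{equation}\label{ELin}
\cL\phi=-\Delta\bigl(\Delta\phi+|A|^2\phi\bigr)+\dv\bigl(\phi\,(H-2A)\nabla H\bigr)+\dv(\phi X^\top)-3\phi ;
\end{equation}
see Appendix~\ref{SA}.
Let $\mathscr S$ be the space of smooth axisymmetric functions $\Sigma\to\mathbb C$ which, with all derivatives, decay faster than any power of $|X|$.

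\begin{thm}\label{TI}
There are constants $\alpha_*>0$ and $c_*>0$ such that the following hold for $0<\alpha<\alpha_*$.
\begin{enumerate}
\item[(a)] There is an embedded expander of half angle $\alpha$ with $H>0$.
\item[(b)] For every expander of half angle $\alpha$, the operator $\cL$ has an eigenvalue $\lambda$ with $\re\lambda\ge c_*\alpha^{-2}$ and an eigenfunction in $\mathscr S$.
\end{enumerate}
\end{thm}

We say that a surface $\Gamma_0$ has a \emph{tip of half angle} $\alpha$ at $X_0$ if it coincides with $X_0+C_\alpha$ near $X_0$ and is smoothly embedded elsewhere.
We treat three kinds of initial data.
\begin{enumerate}
\item[(A)] $\Gamma_0=C_\alpha$ and $X_0=0$.
\item[(B)] $\Gamma_0$ is a closed surface with a tip of half angle $\alpha$.
\item[(C)] $\Gamma_0$ has a tip of half angle $\alpha$ and is the graph of a Lipschitz function on $\{x_2\ge0\}\subset\R^2$ which equals $x_2\tan\theta$ outside a compact subset of $\{x_2>0\}$.
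\end{enumerate}
In case (C), solutions are required to satisfy \eqref{E2}.

\begin{thm}\label{TM}
Let $0<\alpha<\alpha_*$, let $\Sigma$ be an embedded expander of half angle $\alpha$, and let $\Gamma_0$ be as in (A), (B) or (C).
Then there are $T>0$ and smooth properly embedded solutions $\{\Gamma_\varepsilon(t)\}_{0<t\le T}$ of \eqref{E1}, indexed by $\varepsilon\in[0,1]$, with the following properties.
\begin{enumerate}
\item[(a)] $\Gamma_\varepsilon(t)\to\Gamma_0$ smoothly away from $X_0$ as $t\to0$, and
\begin{equation}\label{EEst}
d_{\mathcal H}(\Gamma_\varepsilon(t),\Gamma_0)\le Ct^{1/4},\qquad
\sup_{\Gamma_\varepsilon(t)}|\nabla^kA|\le C_kt^{-(k+1)/4}\quad(k\ge0),
\end{equation}
where $d_{\mathcal H}$ is the Hausdorff distance.
\item[(b)] The part of $\Gamma_\varepsilon(t)$ in a fixed neighborhood of $X_0$ (all of it in case (A)) is mapped by $X\mapsto e^{-\tau}(X-X_0)$ to a normal graph over a part of $\Sigma$.
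Its height tends to zero uniformly, with all derivatives, as $t\to0$.
\item[(c)] If $\varepsilon\ne\varepsilon'$, then $\Gamma_\varepsilon(t)\ne\Gamma_{\varepsilon'}(t)$ along a sequence $t\to0$.
\end{enumerate}
In case (A) the solutions are axisymmetric, and the one with $\varepsilon=0$ is $(4t)^{1/4}\Sigma$.
\end{thm}

In case (A), $e^{-\tau}\Gamma_1(t)$ is a non-stationary solution of \eqref{ERes} which converges to $\Sigma$ as $\tau\to-\infty$.
Thus $\Sigma$ is also nonlinearly unstable.

\begin{cor}\label{CC}
There is a closed convex surface $\Gamma_0\subset\R^3$, smooth except at one point, from which uncountably many smooth embedded solutions of \eqref{E1} start.
Each of them encloses the same volume as $\Gamma_0$ and satisfies
\[
\operatorname{Area}\Gamma(t)+\int_0^t\!\int_{\Gamma(t')}|\nabla H|^2\,dt'=\operatorname{Area}\Gamma_0 .
\]
\end{cor}

\begin{cor}\label{CM}
Let $N\ge2$ and $|\theta|<\pi/2$.
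There is a Lipschitz function $u_0$ on $\{x_N\ge0\}\subset\R^N$ whose graph is the initial value of uncountably many smooth embedded solutions of \eqref{E1}, \eqref{E2} satisfying \eqref{EEst}.
For $\theta=0$ one can take the homogeneous function $u_0=(x_{N-1}^2+x_N^2)^{1/2}\cot\alpha$ with any $\alpha<\alpha_*$.
\end{cor}

\begin{proof}[Proof of the corollaries from Theorems~\ref{TI} and \ref{TM}]
For Corollary~\ref{CC} we use case (B).
The volume and energy identities hold between positive times.
By (b), the area of $\Gamma_\varepsilon(t)$ within distance $\rho$ of $X_0$ is $O(\rho^2+t^{1/2})$.
Together with (a), this shows that area and volume are continuous at $t=0$.

For Corollary~\ref{CM} with $N=2$ we use case (C).
If $\theta=0$, we may instead restrict the solutions of case (A) to $\{x_2\ge0\}$, where \eqref{E2} holds by symmetry.
For $N\ge3$ we take the product with $\R^{N-2}$.
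\end{proof}

\begin{remark}
The solutions are embedded, but we do not assert that they are graphs for $t>0$.
Uniqueness among solutions which remain graphs of large slope is not decided here.
We also do not determine the critical angle, nor whether the unstable tips later pinch off.
\end{remark}

In Sections~\ref{SE}--\ref{SL}, $C$ and $c$ denote positive absolute constants unless stated otherwise.

\section{Estimates of profile curves}\label{SE}

Let $(r(s),z(s))$ be the profile curve of a surface of revolution, parametrized by arc length from the axis.
We write $(r',z')=(\cos\beta,\sin\beta)$ and $\n=(-\sin\beta,\cos\beta)$.
The principal curvatures are $\beta'$ and $\sin\beta/r$.
For $s>0$ put
\[
(r,z)=R(\cos\chi,\sin\chi),\quad|\chi|<\pi/2,\qquad\psi=\beta-\chi .
\]
Then $R'=\cos\psi$, $\chi'=\sin\psi/R$ and $X\cdot\n=-R\sin\psi$.
With the flux $J=rH'$, equation \eqref{EExp} reads
\begin{equation}\label{EODE}
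\begin{gathered}
\beta'=H-\frac{\sin\beta}{r},\qquad H'=\frac Jr,\qquad J'=rR\sin\psi,\\
r(0)=\beta(0)=J(0)=0,\qquad (z(0),H(0))=(z_0,H_0)=:p .
\end{gathered}
\end{equation}
Near the axis we may use $r$ as the variable.
Then $r\sin\beta=\int_0^rHr\,dr$ and $J=\int_0^r(r\tan\beta-z)r\,dr$, and the resulting integral equations for $(z,H)$ are solved by contraction.
Thus each $p$ gives a unique solution, which depends continuously on $p$ and generates a smooth surface.
It is analytic for $s>0$, and it exists for all $s$ unless $r$ tends to zero at a finite $s$.

We set
\[
M=\int_0^sr^2z'\,ds,\qquad E=\int_0^s\Bigl(\frac{J^2}r+2r\Bigr)ds .
\]
Note that $E'\ge2|J|$ and $E\ge r^2$.
We have
\begin{equation}\label{EId}
2J=3M-zr^2,\qquad E=HJ+rR\cos\psi=\frac r2\,(H^2+R^2)' .
\end{equation}
The second formula is the integrated form of $\Delta(H^2+|X|^2)=2|\nabla H|^2+4$, which is due to \cite{RW,GK25}.
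We compare $E$ with a corrected version $S$ of $rR$, where $\pi rR$ is the area of the cone spanned by the circle of parameter $s$.
Define
\[
S=(r^2R^2+2Jz)_+^{1/2}=(r^4+3Mz)_+^{1/2},\qquad W=E-S-\frac{25}E .
\]
Where $S>0$, we have
\begin{equation}\label{ES}
S'=\frac{2r^2R\cos\psi+J\sin\beta}{S},\qquad
\Bigl(\log\frac S{R^2}\Bigr)'=\frac{J(\sin\beta-4\sin\chi\cos\psi)}{S^2}.
\end{equation}

\begin{lem}\label{LW}
Every solution of \eqref{EODE} has the following properties for $s>0$.
\begin{enumerate}
\item[(a)] $|S-rR|\le2|J|/r$ and $S\le1+3E$.
\item[(b)] $W<0$ at each zero of $J$.
\item[(c)] $\min\{W,2\}$ is nondecreasing on $\{E\ge10\}$.
\item[(d)] If $E(s_1)\le10$ or $W(s_1)\le0$, then
\begin{equation}\label{EDis}
\int_0^{s_1}\Bigl(\frac{J^2}r+4r(1-\cos\psi)\Bigr)ds\le88 .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The first inequality in (a) follows from $|S^2-r^2R^2|\le2|J|R$.
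With \eqref{ES} it gives
\[
|S'-2r\cos\psi|\le5|J|/S .
\]
Hence $S'\le2r+5|J|\le3E'$ where $S\ge1$, and $S(0)=0$ gives $S\le1+3E$.
If $J=0$, then $E\le rR=S$ by \eqref{EId}, which is (b).

Suppose that $E\ge10$ and $W\le2$ at some point.
Then $S\ge E/2$ there, so
\[
W'\ge\frac{J^2}r+2r(1-\cos\psi)-\frac{10|J|}E+\frac{50r}{E^2}\ge\frac{J^2}{2r}+2r(1-\cos\psi).
\]
This proves (c).
The integrand in \eqref{EDis} is at most $4E'$, so $\{E\le10\}$ contributes at most $40$.
By (a), $W\ge-24$ where $E=10$.
The last inequality thus bounds the remaining contribution by $48$.
\end{proof}

We call a solution \emph{tame} if it exists for all $s$, $E\to\infty$, and $W\le0$ on $\{E\ge10\}$.
A tame solution satisfies \eqref{EDis} with $s_1=\infty$.

\begin{prop}\label{PT}
For each tame solution there is $q\in(0,1]$ with the following properties.
\begin{enumerate}
\item[(a)] $|\log(S/(qR^2))|\le10/E$ on $\{E\ge10\}$.
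\item[(b)] $|p|\le C/q$.
\item[(c)] $K:=\max\{1,\sup|A|\}$ is finite and $1/q\le CK^2$.
The set $\{|A|>1\}$ has area at most $CK^2$ and lies in $\{|X|\le CK^2\}$.
\item[(d)] As $s\to\infty$, we have $R'\to1$, $\cos\chi\to q$ and $(R\partial_R)^k\chi\to0$ for all $k\ge1$.
\end{enumerate}
The profile curve of an expander of half angle $\alpha$ is tame, with $q=\sin\alpha$.
\end{prop}

\begin{proof}
On $\{E\ge10\}$ we have $E/2\le S\le4E$.
By \eqref{ES}, $|(\log(S/R^2))'|\le20|J|/E^2\le10E'/E^2$.
This gives (a) with some $q>0$, and
\begin{equation}\label{ERE}
cE\le qR^2\le CE\quad\text{on }\{E\ge10\}.
\end{equation}

\emph{Step 1: the curvature far from the tip.}
Every unit interval in $\{E\ge10\}$ contains a point with $J^2\le88r$.
There $25\le S^2\le r^2R^2+19r^{1/2}R$, so $R\ge1$ and $S\le C(1+r)R$.
Since $E$ is increasing and $|r'|\le1$, \eqref{ERE} yields
\begin{equation}\label{Er}
2+r\ge c\,(qE)^{1/2}\quad\text{on }\{E\ge10\}.
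\end{equation}
In particular $r\to\infty$, and $q\le C$ because $r^2\le E$.

Let $r_1=r(s_1)\ge2$.
By \eqref{EDis}, the oscillation of $H$ on $I=[s_1,s_1+1]$ and the norm $\|e^{i\psi}-1\|_{L^2(I)}$ are at most $Cr_1^{-1/2}$.
Since $\psi'=H-\sin\beta/r-\sin\psi/R$, it follows that
\[
\bigl\|e^{iH(s_1)y}-e^{-i\psi(s_1)}\bigr\|_{L^2(0<y<1)}\le Cr_1^{-1/2}.
\]
The distance of $e^{ihy}$ from the constants in $L^2(0,1)$ is at least $c\min\{|h|,1\}$.
Hence
\begin{equation}\label{EFar}
|H|+|e^{i\psi}-1|\le Cr^{-1/2}
\end{equation}
wherever $r$ exceeds an absolute constant.
By \eqref{Er} there is therefore an absolute constant $C_1$ with $C_1/q\ge10$ and $|A|\le1$ on $\{E\ge C_1/q\}$.
At the point where $E=C_1/q$ we have $|H|\le2$ and $R\le C/q$.
As $H^2+R^2$ is increasing by \eqref{EId}, (b) follows.

\emph{Step 2: proof of (c).}
Since $|\sin\beta|\le Kr$, we have $|r'|>1/2$ wherever $r<1/(2K)$.
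The set $\{r<1/(2K)\}$ can thus have no component other than the one containing $s=0$, and
\begin{equation}\label{ECap}
r(s)\ge\tfrac12\min\{s,1/K\}.
\end{equation}
Let $I=\{200\le E\le400\}$.
By \eqref{EDis}, $\int_Ir\ge56$, and $s^2\ge\int_0^s2r\ge112$ on $I$.
Lemma~\ref{LW}(a) gives
\[
\frac{28}K\min_IR\le\int_Ir^2R\le\int_I(rS+2|J|)\le C .
\]
By \eqref{ERE}, $1/q\le CK^2$.
The part $\{E\le C_1/q\}$ of the surface has area at most $\pi C_1/q$.
Moreover $R\le C/q$ on $\{10\le E\le C_1/q\}$, and the arc $\{E\le10\}$ has length at most $11K$ by \eqref{ECap}.
This proves (c).

\emph{Step 3: proof of (d).}
By \eqref{EFar} we may assume $\psi\to0$, after subtracting a multiple of $2\pi$.
Since $J'=o(rR)$ and $J^2\le88r$ somewhere in each unit interval, $J/r=o(R)$.
By Lemma~\ref{LW}(a), $\cos\chi=r/R\to q$, so $q\le1$.
Put
\[
\ell=\log R,\qquad\delta=R^{-4/3},\qquad\xi=\tfrac34R^{4/3},\qquad Y=(\psi,\,R^{-1/3}H,\,R^{-2/3}H').
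\]
Then $\partial_\xi=\delta\partial_\ell$, $\partial_\ell\chi=\tan\psi$, and \eqref{EODE} becomes
\[
\cos\psi\;\partial_\xi Y=\begin{pmatrix}Y_2\\Y_3\\\sin\psi\end{pmatrix}
-\delta\begin{pmatrix}\sin\psi+\sin\beta/\cos\chi\\ \frac13Y_2\cos\psi\\ Y_3(\frac23\cos\psi+\cos\beta/\cos\chi)\end{pmatrix}.
\]
We know that $Y_1,Y_2\to0$.
By the second equation, $Y_3=o(1)$ somewhere in each unit $\xi$-interval.
The third equation then gives $Y_3\to0$.

Suppose that $\partial_\ell^jY\to0$ for $j<k$.
Applying $\partial_\ell^k$ to the system, we see that $Z=\partial_\ell^kY$ satisfies
\[
\partial_\xi Z=(\mathsf M+o(1))Z+o(1),
\]
where $\mathsf M$ is the cyclic permutation matrix.
The system also shows that all $\xi$-derivatives of $Y$ are bounded, so $Z=O(\xi^k)$.
The eigenvalues of $\mathsf M$ are the cube roots of unity, and none is purely imaginary.
By exponential dichotomy, a polynomially bounded solution $Z$ tends to zero.
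This proves (d) by induction.

Finally consider an expander.
By \eqref{EEnd} and \eqref{EExp}, $H$ and $J$ are $O(R^{-1})$ and $\psi=O(R^{-4})$ modulo $2\pi$.
Hence $E-rR\to0$ and $S-rR\to0$, so $W\to0$.
By Lemma~\ref{LW}(c) the solution is tame, and $q=\sin\alpha$ by (d).
\end{proof}

Conversely, by (d), a tame solution with $z>0$ and $q<1$ generates an expander of half angle $\arcsin q$.
Since $\chi'=O(R^{-5})$, every expander lies at finite Hausdorff distance from its cone.

\section{Construction of expanders}\label{SC}

We shoot from the axis with $p$ in the quadrant $[0,\infty)^2$.
For $H_0>0$, let $(0,s_p)$ be the maximal interval on which the solution exists and
\[
H>0,\qquad0<\beta<\pi .
\]
On this interval $z$ and $M$ are positive and increasing, and $-\pi/2<\psi<\pi$.
We need to know that a solution which leaves this region through $H=0$ does so transversally.
Put
\[
F=r\sin\beta-\tfrac12Hr^2,\qquad\Phi=HF+rJ\psi .
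\]
The quantity $F$ is the classical first integral for Delaunay surfaces.
We have $\beta'=H/2-F/r^2$ and
\begin{equation}\label{EPhi}
\Phi'=(r^2R-J\sin\chi)\,\psi\sin\psi-J\cos\chi\int_0^\psi y\sin y\,dy .
\end{equation}
The integral has the sign of $\psi$, and its modulus is at most $\psi\sin\psi$ if $|\psi|\le\pi/2$.
Also $J\ge-r^2R/2$ by \eqref{EId}.
Thus on $(0,s_p)$,
\begin{equation}\label{EPhi2}
\Phi'\ge\tfrac12r^2R\,\psi\sin\psi\ \ \text{if }J\le0,\qquad
\Phi'\ge(r^2R-J)\,\psi\sin\psi\ \ \text{if }J\ge0\ge\psi .
\end{equation}

\begin{lem}\label{LT}
There is $\Lambda_0>0$ with the following property.
Let $z_0,H_0>0$ and $|p|\ge\Lambda_0$.
If $s_p<\infty$, $r(s_p)>0$ and $H(s_p)=0$, then $J(s_p)<0$ and $\psi(s_p)<0$.
\end{lem}

\begin{proof}
Clearly $J(s_p)\le0$.
Suppose that the conclusion fails.
Then $J\psi\le0$ at $s_p$, that is, $\Phi(s_p)\le0$.
We show that $|p|$ is bounded.

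\emph{Step 1.}
By analyticity, and since $\psi(0+)=-\pi/2$, the function $\psi$ has finitely many zeros in $(0,s_p)$.
Let $\sigma_1$ be the last one at which $\psi'\le0$, or $\sigma_1=0$ if there is none.
At such a zero $\beta'\le0$, so $F>0$.
In either case $\Phi(\sigma_1)\ge0$.

On $(\sigma_1,s_p)$, $\psi$ is first negative and then positive, where either part may be empty.
So $J$ first decreases and then increases to $J(s_p)\le0$.
Hence there is $\sigma_2$ with
\[
J>0,\ \psi<0\ \text{ on }(\sigma_1,\sigma_2),\qquad J<0\ \text{ on }(\sigma_2,s_p).
\]
Here $\sigma_2<s_p$, because $H$ has to decrease to zero.
On $(\sigma_1,\sigma_2)$ we have $0<\beta<\chi$, so $J$ decreases, $r$ and $R$ increase, and $|\sin\psi|\le\cos\beta=r'$.

If $J\le r^2R$ throughout $(\sigma_1,\sigma_2)$, then \eqref{EPhi2} gives $\Phi(s_p)>0$.
So there is $\sigma\in(\sigma_1,\sigma_2)$ with $J=r^2R$ at $\sigma$.
Put
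\[
\rho=r(\sigma),\qquad R_1=R(\sigma),\qquad h=H(\sigma),\qquad\eta=\rho^3R_1 .
\]
On $(\sigma_1,\sigma)$ we have $-J'\le R_1rr'$.
Hence $J\le\frac32\rho^2R_1$ there, while $\Phi'\ge-\frac\pi2Jr'$.
On $[\sigma,s_p]$, $\Phi$ is nondecreasing.
We conclude that
\begin{equation}\label{EBox}
-\tfrac{3\pi}4\eta\le\Phi\le0,\qquad|J|\le r^2R\qquad\text{on }[\sigma,s_p].
\end{equation}
Since $|J'|\le rR$, we have $J\ge\frac12\rho^2R_1$ on $[\sigma,\sigma+\rho/4]$.
In particular $\sigma_2>\sigma+\rho/4$.
By Lemma~\ref{LW}(b), \eqref{EDis} holds with $s_1=\sigma_2$, and this gives
\begin{equation}\label{ERho}
\rho^2R_1\le C .
\end{equation}

\emph{Step 2.}
We claim that
\begin{equation}\label{Eh}
(\rho+8\pi/h)(R_1+8\pi/h)>h^2/(16\pi).
\end{equation}
Otherwise $rR\le h^2/(16\pi)$ on $I=[\sigma,\sigma+8\pi/h]\cap[\sigma,s_p]$.
By \eqref{EBox}, $|H'|\le rR$, so $H\ge h/2$ on $I$ and $s_p\notin I$.
Also $HF\le\pi r^3R$, so $\beta'\ge H/2-\pi rR/H\ge h/8$.
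Then $\beta$ increases by at least $\pi$ on $I$, which is impossible.

\emph{Step 3.}
Suppose that the conclusion fails along a sequence with $|p|\to\infty$.
Since $h^2+R_1^2\ge|p|^2$ and $\rho\le R_1$, \eqref{Eh} forces $R_1\to\infty$.
By \eqref{ERho}, $\rho\to0$ and $\eta\to0$.
Moreover $\rho h\to0$.
Indeed, if $\rho h$ stayed away from zero along a subsequence, \eqref{Eh} would give $(\rho h)^2=O(\eta)$.

Put $s=\sigma+\rho y$, $\hat r=r/\rho$, $\hat H=\rho H$ and $\hat J=J/(\rho^2R_1)$.
Then
\[
\hat r_y=\cos\beta,\quad\beta_y=\hat H-\frac{\sin\beta}{\hat r},\quad\hat H_y=\eta\frac{\hat J}{\hat r},\quad\hat J_y=\hat r\frac R{R_1}\sin\psi,\qquad\hat r(0)=\hat J(0)=1 .
\]
For bounded $y$ we have $R/R_1\to1$ and $\chi\to\pi/2$.
Along a subsequence the solutions converge, locally uniformly on $[0,\infty)$, to a solution with $\hat H=0$ and $\beta(0)\in[0,\pi/2]$.
In the limit $\psi=\beta-\pi/2$ is negative and nonincreasing for $y>0$, $\hat r$ increases to infinity, and $\hat J=(3-\hat r^2)/2$.
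So $(\sigma_2-\sigma)/\rho$ converges to the point $y_2$ where $\hat r=\sqrt3$.

Fix $L>y_2$.
Far along the sequence, $J\psi>0$ on $(\sigma_2,\sigma+\rho L]$, so $s_p>\sigma+\rho L$.
By \eqref{EPhi2} and \eqref{EBox}, the limit satisfies
\[
\frac12\int_{y_2}^L\hat r^2\,\psi\sin\psi\,dy\le\frac{3\pi}4 .
\]
This is false for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TI}(a)]
In the quadrant $[0,\infty)^2$ consider the sets
\begin{align*}
\mathcal U&=\{p\mid\text{for some }s_1,\ \beta<\pi\text{ on }[0,s_1]\text{ and }H(s_1)<0\},\\
\mathcal V&=\{p\mid\text{for some }s_1,\ H>0\text{ on }[0,s_1]\text{ and }\beta(s_1)>\pi\}.
\end{align*}
They are disjoint and relatively open.
If $H_0=0<z_0$, then $J<0$ for small $s>0$, so $p\in\mathcal U$.

Let $z_0=0<H_0$.
Then $R\sin\psi=\int_0^s\sin(\beta(s)-\beta(y))\,dy$.
As long as $\beta$ is increasing and at most $\pi$, we thus have $J>0$.
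Since $F'=-rJ/2$, we also have $F<0$, and $\beta'\ge H_0/2+|F|/r^2$ with $|F|$ increasing.
If $r$ tended to zero, the integral of $r^{-2}$ would diverge.
So $\beta$ crosses $\pi$ before this can happen, and $p\in\mathcal V$.

Let $\mathcal Z$ be the set of relative boundary points $p$ of $\mathcal U$ with $|p|\ge\Lambda_0$.
We show that for $p\in\mathcal Z$ the solution is tame and $s_p=\infty$.
Since $p\notin\mathcal U\cup\mathcal V$, we have $z_0,H_0>0$.
Suppose that $s_p<\infty$ and $r(s_p)>0$.
If $H(s_p)=0$, then $p\in\mathcal U$ by Lemma~\ref{LT}.
If $H(s_p)>0$, then $\sin\beta=0$ and $\beta'>0$ at $s_p$, so $\beta(s_p)=\pi$ and $p\in\mathcal V$.
Hence either $s_p=\infty$, or $r\to0$ as $s\to s_p$.

Next suppose that $E>10$ and $W>0$ at some $s_1<s_p$.
Take $p_j\in\mathcal U$ with $p_j\to p$.
For large $j$ the same inequalities hold for $p_j$.
By Lemma~\ref{LW}(b), (c), the corresponding flux $J_j$ has no zero in $[s_1,s_{p_j}]$.
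Since $s_{p_j}$ is the first zero of $H_j$, we get $J_j<0$ there.
As $\liminf s_{p_j}\ge s_p$, it follows that $J\le0$ on $[s_1,s_p)$.
Then $zr^2\ge3M(s_1)>0$, so $s_p=\infty$.
Also $E\le rR$ by \eqref{EId}, and Lemma~\ref{LW} gives
\[
0<\min\{W(s_1),2\}\le W\le rR-S\le-2H'\quad\text{on }[s_1,\infty).
\]
This contradicts $H>0$.
Thus $W\le0$ on $\{E\ge10\}$, and \eqref{EDis} holds up to $s_p$.

Suppose that $s_p<\infty$, or that $s_p=\infty$ and $E$ is bounded.
In both cases $r\to0$ and $z$ is bounded; in the second case we use $3Mz\le(1+3E)^2$.
By \eqref{EId}, $J$ then has a positive lower bound near $s_p$, which contradicts \eqref{EDis}.
So the solution is tame.

The surface given by $p\in\mathcal Z$ has $H>0$, and it is embedded because $z'>0$.
The number $q(p)$ of Proposition~\ref{PT} is continuous on $\mathcal Z$ by (a) of that proposition, and $q(p)\le C/|p|$.
For $\Lambda>\Lambda_0$, the part $\Lambda_0\le|p|\le\Lambda$ of the quadrant is a topological square, and the closed set $\mathcal Z$ separates its two straight sides.
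Hence $\mathcal Z$ contains a continuum which meets both $|p|=\Lambda_0$ and $|p|=\Lambda$.
Let $q_0>0$ be the minimum of $q$ on $\mathcal Z\cap\{|p|=\Lambda_0\}$.
Letting $\Lambda\to\infty$, we see that $q$ takes every value in $(0,q_0)$.
\end{proof}

\section{Linear instability}\label{SL}

In this section all functions are axisymmetric, and all operators commute with rotations about the axis.
We write $\|\cdot\|$ for the $L^2$ norm and the operator norm, and $D=-\Delta$.
We put $\|\phi\|_{H^k}=\|(1+D)^{k/2}\phi\|$.

\begin{lem}\label{LS}
On an expander, or a dilation of one, let $\mathcal A=\Delta^2-\kappa X^\top\cdot\nabla+\mathcal Q$.
Here $\kappa\in\R$, and $\mathcal Q$ is a differential operator of order at most three whose coefficients are bounded with all derivatives.
Assume that $\re\langle\mathcal A\phi,\phi\rangle\ge a\|\phi\|_{H^2}^2$ for some $a>0$ and all $\phi\in C_c^\infty$.
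Then for each $f\in H^{-2}$ the equation $\mathcal A\phi=f$ has a unique distributional solution $\phi\in H^2$, and $\|\phi\|_{H^2}\le a^{-1}\|f\|_{H^{-2}}$.
\end{lem}

\begin{proof}
For existence, apply the Lax--Milgram theorem on an exhausting sequence of bounded domains and take a weak limit.
For uniqueness let $\mathcal A\phi=0$.
Take $\vartheta_\rho=\vartheta(|X|/\rho)$, where $\vartheta\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$.
The coefficients of $[\mathcal A,\vartheta_\rho]$, including $X^\top\cdot\nabla\vartheta_\rho$, are bounded with all derivatives uniformly in $\rho\ge1$, and they vanish for $|X|\le\rho$.
So $\mathcal A(\vartheta_\rho\phi)\to0$ in $H^{-2}$, and $\phi=0$ by coercivity.
\end{proof}

\begin{lem}\label{LF}
Let $\Sigma$ be an expander and let $\re\lambda\ge0$.
If $\phi\in H^2$ and $(\lambda-\cL)\phi\in\mathscr S$, then $\phi\in\mathscr S$.
If $\lambda$ is not an eigenvalue of $\cL$ in $\mathscr S$, then $\lambda-\cL$ maps $\mathscr S$ onto $\mathscr S$.
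The real parts of the eigenvalues are bounded above.
\end{lem}

\begin{proof}
Constants may depend on $\Sigma$ in this proof.
Up to terms of order at most two whose coefficients decay with all derivatives, $\cL$ equals $-\Delta^2+X^\top\cdot\nabla-1$.
Also $\dv X^\top\to2$ at infinity.
By interpolation there is $0\le\Theta\in C_c^\infty$ such that $\lambda-\cL+\Theta$ is coercive, as in Lemma~\ref{LS}, whenever $\re\lambda\ge0$.
In particular there is no eigenvalue with $\re\lambda\ge\max\Theta$.
Multiplication by $\Theta$ is compact from $H^2$ to $H^{-2}$, so $\lambda-\cL$ obeys the Fredholm alternative in $H^2$.
It remains to prove the first assertion.

Fix $k$ and let $m=(\langle X\rangle^{-1}+\delta)^{-k}$, where $\langle X\rangle=(1+|X|^2)^{1/2}$ and $0<\delta<1$.
Then
\[
m(\lambda-\cL)m^{-1}=\lambda-\cL+X^\top\cdot\nabla\log m+\mathcal Q_m .
\]
Here $X^\top\cdot\nabla\log m\ge0$.
The operator $\mathcal Q_m$ has order three, and its coefficients and their derivatives are $O(\langle X\rangle^{-1})$ uniformly in $\delta$.
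So this operator becomes coercive, uniformly in $\delta$, after we add a fixed $\Theta_k\in C_c^\infty$.
We apply Lemma~\ref{LS} to $m\phi$ and let $\delta\to0$.
This gives $\langle X\rangle^k\phi\in H^2$ for all $k$.
Interior estimates for $\Delta^2$ on unit balls, in which the drift costs one power of $\langle X\rangle$ at each step, now give $\phi\in\mathscr S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TI}(b)]
By Proposition~\ref{PT}, $K^2\ge c/\alpha$.
So we may assume that $K=\max|A|$ is as large as we wish.
We work on the dilated surface $K\Sigma$, keeping the same letters, and put $\kappa=K^{-4}$.
By \eqref{EExp}, \eqref{EDis} and \eqref{ECap},
\begin{equation}\label{ESc}
\max|A|=1,\qquad\Delta H=-\kappa X\cdot\n,\qquad\|\nabla H\|\le C/K,\qquad r\ge\tfrac12\min\{s,1\}.
\end{equation}
Choose a smooth $w$ with $0\le w\le|A|$, such that $w=|A|$ where $|A|\ge2/K$ and $w=0$ where $|A|\le1/K$.
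By Proposition~\ref{PT}(c),
\begin{equation}\label{Ew}
\int w^2\le CK^4,\qquad|X|\le CK^3\ \text{ on }\operatorname{supp}w .
\end{equation}
Since $|A|\le1$, the surface is locally a graph over discs of a fixed radius with uniform $C^{1,1}$ bounds.
Hence $\|\phi\|_\infty\le C\|\phi\|_{H^2}$.
The operator $\kappa\cL$ now has the form
\begin{gather*}
\kappa\cL=-D^2+Dw^2+\mathcal P,\\
\mathcal P\phi=D\bigl((|A|^2-w^2)\phi\bigr)+\dv\bigl(\phi(H-2A)\nabla H\bigr)+\kappa\dv(\phi X^\top)-3\kappa\phi .
\end{gather*}
It suffices to find an eigenvalue of $\kappa\cL$ with real part at least $c$.
For $\re\lambda>0$ we set
\[
G(\lambda)=D(\lambda+D^2)^{-1},\qquad B_0(\lambda)=wG(\lambda)w .
\]

\emph{Step 1: a volume-preserving variation which decreases area.}
Let $|A|=1$ at $s=s_0$, and put $r_0=1+r(s_0)$.
Within unit distance of this circle $|\Delta H|\le C/K$, by \eqref{ESc} and \eqref{Ew}.
Interior elliptic estimates bound first $H$ and then $A$ in a H\"older norm near the circle.
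Thus
\[
\int_{s_0}^{s_0+1}w^2r\,ds\ge c_1r_0
\]
with an absolute $c_1>0$.
Take a logarithmic cut-off $\vartheta_1\in C_c^\infty(\R)$, $0\le\vartheta_1\le1$, equal to $1$ on $[-1,1]$, with $\int\vartheta_1'(y)^2(1+|y|)\,dy\le c_1/4$.
Since $r\le r_0(1+|s-s_0|)$, the function $\phi_1=\vartheta_1(s-s_0)$ satisfies
\[
\int\phi_1'^2r\,ds\le c_1r_0/4,\qquad\int\phi_1r\,ds\le Cr_0 .
\]
Fix a nonzero $0\le\vartheta_2\in C_c^\infty(1,2)$ and put $\phi_2=\vartheta_2((s-s_0)/L)$ for large $L$.
Choose $b$ so that $\phi=\phi_1-b\phi_2$ satisfies $\int\phi r\,ds=0$.
We claim that $b^2\int\phi_2'^2r\,ds\le Cr_0/L$.
If $r_0\ge8L$, this holds because $r$ is comparable to $r_0$ on $\operatorname{supp}\phi_2$.
If $r_0\le8L$, then $1/2\le r\le10L$ there, so $b\le Cr_0/L$ and $\int\phi_2'^2r\,ds\le C$, and the claim follows again.

Fix $L$ as a large absolute constant.
Then $\phi\in H^1$ and $\|w\phi\|^2-\|\nabla\phi\|^2\ge cr_0$.
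Moreover $\phi=\dv\mathbf y$ with $\mathbf y=r^{-1}(\int_0^s\phi r\,ds)\,\partial_s$.
This field is supported in $|s-s_0|\le2L$, and it is bounded by $C$ because of \eqref{ESc} and $|r'|\le1$.
Hence $\|D^{-1/2}\phi\|^2\le\|\mathbf y\|^2\le Cr_0$.
For an absolute $\lambda_*>0$ we obtain
\[
\|G(\lambda_*)^{-1/2}\phi\|^2=\|\nabla\phi\|^2+\lambda_*\|D^{-1/2}\phi\|^2\le\|w\phi\|^2 .
\]
So $\|B_0(\lambda_*)\|=\|wG(\lambda_*)^{1/2}\|^2\ge1$.
For $\lambda>0$ the operator $B_0(\lambda)$ is nonnegative and $\|B_0(\lambda)\|\le1/(2\sqrt\lambda)$.
By continuity,
\begin{equation}\label{ESing}
I-B_0(\lambda_0)\ \text{ is not invertible for some }\lambda_0\in[\lambda_*,1/4].
\end{equation}

From now on $\lambda$ lies in the fixed rectangle $\mathcal O=\{\lambda_*/2<\re\lambda<5,\ |\im\lambda|<1\}$.
We note that
\begin{equation}\label{EOff}
\|(I-B_0(\lambda))f\|\ge c\,|\im\lambda|\,\|f\| .
\end{equation}
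Indeed, let $\|f\|=1$ and let $\mathfrak m$ be the spectral measure of $D$ for $wf$, which has mass at most one.
Then $\langle B_0f,f\rangle=\int y(\lambda+y^2)^{-1}d\mathfrak m(y)$.
If this number has modulus at most $1/2$, \eqref{EOff} is clear.
Otherwise $\int_{y\le4}y|\lambda+y^2|^{-1}d\mathfrak m\ge1/4$, and therefore
\[
|\im\langle B_0f,f\rangle|=|\im\lambda|\int\frac{y\,d\mathfrak m}{|\lambda+y^2|^2}\ge c\,|\im\lambda| .
\]

\emph{Step 2: the perturbation.}
Since $\dv X^\top=2+HX\cdot\n$, \eqref{ESc} gives
\[
\kappa\re\langle\dv(\phi X^\top),\phi\rangle=\kappa\|\phi\|^2+\frac12\int\nabla H\cdot\nabla(H|\phi|^2),\qquad\phi\in C_c^\infty .
\]
Consequently
\[
\re\langle\mathcal P\phi,\phi\rangle\le CK^{-2}\|\phi\|\|D\phi\|+C\|\nabla H\|\|\phi\|_\infty\|\nabla\phi\|+\|\nabla H\|^2\|\phi\|_\infty^2\le\frac CK\|\phi\|_{H^2}^2 .
\]
By Lemma~\ref{LS}, for large $K$ the inverse $\mathcal R(\lambda)=(\lambda+D^2-\mathcal P)^{-1}:H^{-2}\to H^2$ exists on $\mathcal O$, with norm at most $C$.
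It is holomorphic by the resolvent identity.
Define
\[
B(\lambda)=w\mathcal R(\lambda)Dw .
\]
If $B(\lambda)f=f\ne0$, then $\phi=\mathcal R(\lambda)Dwf\in H^2$ satisfies $w\phi=f$ and $\kappa\cL\phi=\lambda\phi$.
By Lemma~\ref{LF}, $\phi\in\mathscr S$.
So we have to show that $1$ is an eigenvalue of $B(\lambda)$ for some $\lambda\in\mathcal O$.

The operator $\mathcal RDw$ maps $L^2$ to bounded continuous functions with norm at most $C$.
Hence the Hilbert--Schmidt norm of $B$ satisfies
\begin{equation}\label{EHS}
\|B(\lambda)\|_{\mathrm{HS}}^2\le C\int w^2\le CK^4 .
\end{equation}
Next we show that
\begin{equation}\label{EDiff}
\|B(\lambda)-B_0(\lambda)\|\le C/K .
\end{equation}
Let $\|f\|=1$ and $v=G(\lambda)wf$, so that $\|v\|_{H^2}\le C$.
We have $v=(v_++v_-)/2$ with $(D\pm i\sqrt\lambda)v_\pm=wf$.
For $m=\min\{|X|,j\}$,
\[
(D\pm i\sqrt\lambda)(mv_\pm)=mwf-\nabla m\cdot\nabla v_\pm-\dv(v_\pm\nabla m).
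\]
By \eqref{Ew}, the right-hand side has $H^{-1}$ norm at most $CK^3$.
Letting $j\to\infty$, we get $\||X|v\|\le CK^3$.
Therefore
\[
\|\mathcal Pv\|_{H^{-2}}\le CK^{-1}\|v\|_{H^2}+\kappa\||X|v\|\le C/K .
\]
Since $\mathcal RDwf=v+\mathcal R\mathcal Pv$, \eqref{EDiff} follows.

\emph{Step 3: conclusion.}
Suppose that $1$ is not an eigenvalue of $B(\lambda)$ for any $\lambda\in\mathcal O$.
Since $B$ is compact, $(I-B)^{-1}$ is then holomorphic on $\mathcal O$.
We use the regularized determinant
\[
d(\lambda)={\det}_2(I-B(\lambda))=\prod_j(1-b_j)e^{b_j},
\]
where $b_j$ are the eigenvalues of $B(\lambda)$.
It is holomorphic and has no zeros.
The classical inequalities of Schur and Carleman \cite[Sections~XI.6, XI.9]{DS} state that
\[
\sum_j|b_j|^2\le\|B\|_{\mathrm{HS}}^2,\qquad|d|\,\bigl(1+\|(I-B)^{-1}\|\bigr)\le\exp\bigl(C(1+\|B\|_{\mathrm{HS}}^2)\bigr).
\]
By \eqref{EHS}, the function $CK^4-\log|d|$ is positive and harmonic on $\mathcal O$.
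Since $\|B(4)\|\le1/2$, we have $\log|d(4)|\ge-\|B(4)\|_{\mathrm{HS}}^2\ge-CK^4$.
Harnack's inequality now gives $\log|d|\ge-CK^4$, and hence
\begin{equation}\label{ECr}
\|(I-B(\lambda))^{-1}\|\le e^{CK^4},\qquad\tfrac34\lambda_*\le\re\lambda\le4,\quad|\im\lambda|\le\tfrac12 .
\end{equation}

Consider the holomorphic function
\[
\Psi(\lambda)=\exp\bigl(-\cosh(K^{1/2}(\lambda-\lambda_0))\bigr)\,(I-B(\lambda))^{-1}
\]
on the rectangle $|\re\lambda-\lambda_0|\le\lambda_*/4$, $|\im\lambda|\le K^{-1/2}$.
The scalar factor has modulus at most one there.
On the horizontal sides, $\|\Psi\|\le CK^{1/2}$ by \eqref{EOff} and \eqref{EDiff}.
On the vertical sides, \eqref{ECr} gives
\[
\|\Psi\|\le\exp\bigl(CK^4-\tfrac12\cosh(\lambda_*K^{1/2}/4)\bigr)\le1
\]
for large $K$.
By the maximum principle, $\|(I-B(\lambda_0))^{-1}\|\le CK^{1/2}$.
In view of \eqref{EDiff}, $I-B_0(\lambda_0)$ is then invertible for large $K$.
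This contradicts \eqref{ESing}.

Thus $\cL$ has an eigenvalue with real part at least $\lambda_*K^4/2\ge c_*\alpha^{-2}$.
\end{proof}

\section{Proof of non-uniqueness}\label{SP}

Constants may now depend on $\Sigma$ and $\Gamma_0$, but not on $\varepsilon\in[0,1]$.
We say that a function is $O(t^\infty)$ if it and each of its derivatives in space and time is uniformly $O(t^m)$ as $t\to0$, for every $m$.
We first show that an approximate solution of infinite order can be corrected to an exact one.
No spectral information is needed for this.

\begin{lem}\label{LC}
Let $\{\tilde\Gamma(t)\}_{0<t\le t_0}$ be a smooth family of properly embedded surfaces, parametrized by normal motion.
Assume the following.
\begin{enumerate}
\item[(1)] The surfaces $t^{-1/4}\tilde\Gamma(t)$ have tubular neighborhoods of a fixed width, and each $\nabla^kA$ is bounded on them uniformly in $t$.
\item[(2)] $f:=-V-\Delta H$ is $O(t^\infty)$.
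\item[(3)] Either $\tilde\Gamma(t)$ has no boundary, or it lies in $\{x_2\ge0\}$ and coincides with the plane $z=x_2\tan\theta$ in a fixed slab $\{0\le x_2\le d_0\}$, its boundary being the edge of this strip in $\{x_2=0\}$.
\end{enumerate}
Then for some $T>0$ there is a smooth properly embedded solution of \eqref{E1} on $(0,T]$ which differs from $\tilde\Gamma(t)$ by a displacement that is $O(t^\infty)$.
It satisfies \eqref{E2} in the case with boundary.
It is axisymmetric if $\tilde\Gamma$ is, and it equals $\tilde\Gamma$ if $f=0$.
\end{lem}

\begin{proof}
We seek the solution in the form $X+v\mathbf e$.
If there is no boundary, we take $\mathbf e=\n$.
Otherwise we modify $\n$ within the slab, keeping $\mathbf e\cdot\n=1$, so that $\mathbf e$ is vertical near $\{x_2=0\}$.
The problem becomes
\begin{equation}\label{Ev}
v_t+\Delta^2v+\sum_{k\le3}a_k\cdot\nabla^kv=g_0,\qquad
\partial_{\mathbf c}v=g_1,\quad\partial_{\mathbf c}\Delta v=g_3\ \text{ on the boundary},
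\end{equation}
with $\mathbf g=(g_0,g_1,g_3)=(f,0,0)+\mathbf Q(v)$.
Here $\mathbf c$ is the conormal.
The three components of $\mathbf Q$ depend smoothly on the spatial derivatives of $v$ up to orders $4$, $1$ and $3$ respectively, and they vanish to second order at $v=0$.
The boundary operators satisfy the parabolic complementing condition; see \cite[Appendix~A]{GK26}.

Fix $\mu\in(0,1)$.
As in \cite{GK26}, we use scaled norms.
Let $\|\cdot\|_{k+\mu,t}$ be the parabolic H\"older norm of order $k+\mu$ on the time interval $[t/2,t]$, computed after dividing distances on the surface by $t^{1/4}$ and time by $t$.
Put
\[
|v|_t=\|v\|_{4+\mu,t},\qquad[\mathbf g]_t=t\|g_0\|_{\mu,t}+t^{1/4}\|g_1\|_{3+\mu,t}+t^{3/4}\|g_3\|_{1+\mu,t}.
\]
By (1) and (2), after this rescaling the metric and the coefficients are bounded with all derivatives in charts of a fixed size, uniformly in $t$.
We apply the parabolic Schauder theory \cite[Theorem~4.9]{So} in these charts.
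It states that the linear problem \eqref{Ev}, with given compatible H\"older data, is uniquely solvable in $C^{4+\mu,1+\mu/4}$, with norm bounded by the norms of the data and of the initial value.
Thus
\begin{equation}\label{ESch}
|v|_t\le C_*\bigl(|v|_{t/2}+[\mathbf g]_t\bigr),
\end{equation}
where $C_*$ is independent of $t$.

Let $m\ge1$ and $2^m\ge2C_*$.
If $\mathbf g$ vanishes near $t=0$, the solution which vanishes near $t=0$ satisfies
\begin{equation}\label{ESch2}
\sup_{t\le T}t^{-m}|v|_t\le2C_*\sup_{t\le T}t^{-m}[\mathbf g]_t
\end{equation}
by \eqref{ESch}.
By cutting off the data near $t=0$ and passing to the limit, we obtain a solution with \eqref{ESch2} whenever the right-hand side is finite.
By \eqref{ESch} it is the only solution with $|v|_t=O(t^m)$.

The scale-invariant unknown is $t^{-1/4}v$.
Hence
\[
[\mathbf Q(v)-\mathbf Q(\bar v)]_t\le Ct^{-1/4}(|v|_t+|\bar v|_t)\,|v-\bar v|_t\qquad\text{if }|v|_t,|\bar v|_t\le ct^{1/4}.
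\]
By \eqref{ESch2} and (2), the contraction mapping theorem gives a unique solution of the nonlinear problem in the set $\{\sup_{t\le T}t^{-m}|v|_t\le1\}$, if $T$ is small.
Its data satisfy $[\mathbf g]_t=O(t^{2m-1/4})$.
Repeated use of \eqref{ESch2} therefore shows that $|v|_t$ decays faster than any power of $t$.
Higher Schauder estimates on the rescaled intervals show that $v$ is smooth and $O(t^\infty)$.
Embeddedness follows from (1).
The last two assertions follow from the uniqueness of the fixed point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TM}]
We translate $X_0$ to the origin for the construction near the tip.

\emph{Step 1: a formal unstable solution.}
By Theorem~\ref{TI}(b) and Lemma~\ref{LF}, the supremum of the real parts of the eigenvalues of $\cL$ is positive and finite.
Choose an eigenvalue $\lambda$ whose real part exceeds half of this supremum.
Let $\varphi\in\mathscr S$ be an eigenfunction, normalized by $\varphi(P)=1$ at some $P\in\Sigma$.

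For normal graphs $X+\phi\n$ over $\Sigma$, equation \eqref{ERes} reads
\[
\partial_\tau\phi=\cL\phi+\mathcal N(\phi).
\]
Here $\mathcal N$ is a smooth function of the point and of $\phi,\dots,\nabla^4\phi$.
It vanishes to second order at $\phi=0$, and its derivatives grow at most polynomially in $|X|$.
We look for a formal series
\[
\phi=\sum_{j+k\ge1}\zeta^j\bar\zeta^k\phi_{jk},\qquad\zeta=\varepsilon e^{\lambda\tau},\qquad\phi_{10}=\varphi,\quad\phi_{01}=\bar\varphi .
\]
For $j+k\ge2$ we need $(j\lambda+k\bar\lambda-\cL)\phi_{jk}=h_{jk}$, where $h_{jk}\in\mathscr S$ is determined by the terms of lower degree.
By the choice of $\lambda$, the number $j\lambda+k\bar\lambda$ is not an eigenvalue.
Lemma~\ref{LF} gives unique solutions $\phi_{jk}\in\mathscr S$, and $\phi_{kj}=\overline{\phi_{jk}}$.

By Borel's lemma there is a smooth map $\zeta\mapsto\phi[\zeta]$, from $\mathbb C$ to the real functions in $\mathscr S$, which has this Taylor series at $0$.
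The error
\[
(\lambda\zeta\partial_\zeta+\bar\lambda\bar\zeta\partial_{\bar\zeta})\phi-\cL\phi-\mathcal N(\phi)
\]
vanishes to infinite order at $\zeta=0$, as a map into $\mathscr S$.
Since $|\zeta|\le(4t)^{\re\lambda/4}$, the surfaces
\[
\Gamma_\varepsilon^{\rm in}(t)=e^\tau\bigl\{X+\phi[\varepsilon e^{\lambda\tau}]\,\n\bigm|X\in\Sigma\bigr\}
\]
satisfy (2) of Lemma~\ref{LC}.
They satisfy (1) for small $t$, because $\Sigma$ is embedded and asymptotically conical.
In case (A) we take $\tilde\Gamma_\varepsilon=\Gamma_\varepsilon^{\rm in}$.

\emph{Step 2: localization in cases (B) and (C).}
Choose $\rho>0$ so small that the part $\{|x|\le4\rho\}$ of $C_\alpha$ lies in a ball in which $\Gamma_0$ coincides with $C_\alpha$.
Fix a smooth vector field transversal to $\Gamma_0\setminus\{0\}$.
We take it vertical near this part of the cone, and vertical everywhere in case (C).
For graphs in this direction, \eqref{E1} has a unique formal power series solution in $t$ with initial value $\Gamma_0$.
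Its coefficients are local expressions in $\Gamma_0$.
Away from the conical part $\{|x|<\rho\}$, Borel's lemma gives a smooth family $\Gamma^{\rm out}(t)$ with this series.
It solves \eqref{E1} up to $O(t^\infty)$.
In case (C) it remains equal to the plane outside a compact subset of the open half space.

Over $\rho\le|x|\le3\rho$ and for small $t$, the self-similar solution is the graph of $e^\tau U(e^{-\tau}|x|)$.
By \eqref{EEnd}, this function converges to $|x|\cot\alpha$ with all $x$-derivatives as $t\to0$.
By the equation it is then smooth up to $t=0$, and it has the same Taylor series as $\Gamma^{\rm out}$.
Since $\phi[\zeta]\in\mathscr S$, the height of $\Gamma_\varepsilon^{\rm in}$ differs from it by $O(t^\infty)$ in this region.
We interpolate between the heights of $\Gamma_\varepsilon^{\rm in}$ and $\Gamma^{\rm out}$ with a fixed cut-off function.
The resulting family $\tilde\Gamma_\varepsilon$ satisfies the hypotheses of Lemma~\ref{LC} for small $t$.

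\emph{Step 3: conclusion.}
All bounds are uniform in $\varepsilon\in[0,1]$.
So Lemma~\ref{LC} gives solutions $\Gamma_\varepsilon(t)$ on a common interval $(0,T]$.
They inherit (a) and (b) from $\tilde\Gamma_\varepsilon$, and the last assertion of the theorem also follows from the lemma.
The height of $e^{-\tau}\Gamma_\varepsilon(t)$ over the point $P\in\Sigma$ equals
\[
2\varepsilon\re e^{\lambda\tau}+O(e^{2\tau\re\lambda})\qquad\text{as }\tau\to-\infty .
\]
Choose $\tau_n\to-\infty$ such that $e^{\lambda\tau_n}>0$.
The height at $\tau_n$, divided by $2e^{\lambda\tau_n}$, converges to $\varepsilon$.
This proves (c).
\end{proof}

\appendix
\section{Derivation of the identities}\label{SA}

\emph{Profile curves.}
We use
\[
R\cos\psi=r\cos\beta+z\sin\beta,\qquad R\sin\psi=r\sin\beta-z\cos\beta .
\]
Then
\begin{gather*}
(3M-zr^2)'=2r^2\sin\beta-2rz\cos\beta=2J',\\
(HJ)'=J^2/r+HrR\sin\psi,\qquad(rR\cos\psi)'=2r-HrR\sin\psi .
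\end{gather*}
These give \eqref{EId}.
Next,
\[
(r^4+3Mz)'=4r^3\cos\beta+3(r^2z+M)\sin\beta=4r^2R\cos\psi+2J\sin\beta .
\]
This is the first formula in \eqref{ES}.
The second follows from it and from $S^2=r^2R^2+2JR\sin\chi$.
Finally \eqref{EODE} gives $F'=-rJ/2$, so
\begin{align*}
(HF)'&=J(\sin\beta-Hr)=-rJ\beta',\\
(rJ\psi)'&=J\psi\cos\beta+r^2R\,\psi\sin\psi+rJ\beta'-J\cos\chi\sin\psi .
\end{align*}
We add these and insert $\cos\beta=\cos\chi\cos\psi-\sin\chi\sin\psi$.
Since $\sin\psi-\psi\cos\psi=\int_0^\psi y\sin y\,dy$, we obtain \eqref{EPhi}.

\medskip
\emph{The linearized operator.}
Let $g$ be the metric and $da$ the area element.
Under the normal variation $\phi\n$,
\[
\delta g=-2\phi A,\qquad\delta(da)=-H\phi\,da,\qquad\delta\n=-\nabla\phi,\qquad\delta H=\Delta\phi+|A|^2\phi .
\]
Using $\Delta H\,da=\partial_i(\sqrt{\det g}\,g^{ij}\partial_jH)\,dx$ and $\dv X^\top=2+HX\cdot\n$, we get
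\begin{align*}
\delta(\Delta H\,da)&=\dv\bigl(\nabla\delta H+\phi(2A-H)\nabla H\bigr)\,da,\\
\delta(X\cdot\n\,da)&=\bigl(3\phi-\dv(\phi X^\top)\bigr)\,da .
\end{align*}
On a solution of \eqref{EExp}, the sum of the left-hand sides is $\delta(\Delta H+X\cdot\n)\,da=-\cL\phi\,da$.
This gives \eqref{ELin}.

\end{document}
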